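\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\kar}{char}
\DeclareMathOperator{\Band}{Band}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\hG}{\widehat{G}}
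\newcommand{\hO}{\widehat{\cO}}
\newcommand{\oL}{\overline{\Lambda}}
\newcommand{\oH}{\overline{H}}
\newcommand{\op}{\mathrm{op}}

\title[$\tau$-regular components for tame algebras]{On Nodal Curves and Generically $\tau$-regular Components for Tame Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field and $A$ any tame $k$-algebra. We determine the factor algebras of $A$ on which a one-parameter family of bricks is faithful. Only finitely many occur. Each of them is tame concealed, or tubular, or its perfect derived category is a full subcategory of the derived category of a skewed-gentle algebra. For the proof we recover a noncommutative nodal curve from the family. As an application we show, for $\kar(k)\neq 2$, that the non-rigid indecomposable, generically $\tau$-regular components of $A$ are parametrized by simple closed curves on finitely many surfaces. On each of these surfaces the generic E-invariant is a fixed multiple of the geometric intersection number.
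\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Over a tame algebra, an indecomposable, generically $\tau$-regular irreducible component is either the orbit closure of a $\tau$-rigid module, or the closure of a one-parameter family of orbits of bricks \cite[Sec.~3]{GLFS22}. We call components of the second kind \emph{band components}. Gei\ss, Labardini-Fragoso and Schr\"oer \cite{GLFS22} matched them with simple closed curves for the gentle Jacobian algebras of unpunctured surfaces. Gei\ss~\cite{Ge23} described them, together with their E-invariants, for all skewed-gentle algebras. This led to the corresponding picture for punctured surfaces \cite{GLFW}. These results rest on a classification of all indecomposable modules by strings and bands.

For an arbitrary tame algebra no such classification is available. Recent work in this generality concerns the existence of families of bricks and their relation to generic bricks, see \cite{BPS24}, \cite{Sc26} and \cite{MP26}. Algebras with a faithful family of tubes have been determined under additional hypotheses. Lenzing and de la Pe\~na \cite{LP99} proved that a sincere \emph{separating} family of stable tubes characterizes the concealed-canonical algebras. Skowro\'nski \cite{Sk01} showed that without separation there are many more examples, of any nonzero global dimension. The tame algebras arising from his construction were studied in \cite{LS04}.

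A further source of examples is the work of Burban and Drozd \cite{BD18}, who obtain derived tame algebras by tilting from noncommutative nodal curves. We prove that, conversely, every family of bricks over every tame algebra comes from such a curve. So, apart from the tame concealed and the tubular algebras, skewed-gentle algebras account for all band components of tame algebras.

\subsection{Overview}
In Section~\ref{sec:fam} we introduce \emph{homogeneous families}. These are families of pairwise orthogonal, $\tau$-invariant bricks over a possibly disconnected rational curve. Each finite set $\bZ$ of compatible band components of a tame algebra $A$ gives such a family. Although $A$ may have infinitely many band components, only finitely many ideals occur as annihilators $I(\bZ)$, see Proposition~\ref{prp:finite}.

In Section~\ref{sec:order} we consider an algebra $B$ with a faithful homogeneous family. The generic fibre embeds $B$ into a product $\Sigma$ of matrix algebras over rational function fields. The central point of the paper is a decomposition into partial fractions
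\[
\Sigma=\Lambda+\Omega,\qquad B=\Lambda\cap\Omega .
\]
Here $\Omega$ consists of the matrices which are regular at one chosen point on each component of the curve, and $\Lambda$ is an order on the complement of these points. This step does not use tameness.

In Section~\ref{sec:nodal} we assume that $B$ is tame. Then $\Lambda$ is nodal, by a theorem of Drozd. Thus $B$ is obtained by gluing a rigid vector bundle on a union of weighted projective lines. Tameness also bounds the weights. We postpone the proof of this bound to Appendix~\ref{sec:app}.

Section~\ref{sec:class} contains our first main result, Theorem~\ref{thm:class}. A connected algebra $B$ with a faithful homogeneous family is tame if and only if it is tame concealed, or tubular, or
\[
B\cong\End_{D^b(R)}(T)^{\op}\quad\text{with}\quad \Hom(T,T[j])=0\text{ for } j\neq0,
\]
for some skewed-gentle algebra $R$ of finite global dimension. The same list contains all tame algebras with a faithful generalized standard stable tube.

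Finally, in Section~\ref{sec:curves} we prove our second main result, Theorem~\ref{thm:curves}. Let $A$ be tame and $\kar(k)\neq2$. To each block of the finitely many algebras $A/I(\bZ)$ we attach a surface and a constant $\kappa$. The band components supported on this block correspond injectively to simple closed curves, or pairs of disjoint ones, in such a way that
\[
e_A(Z,Z')=\kappa\cdot i(\gamma(Z),\gamma(Z')).
\]
We make no claim about $\tau$-rigid components, nor about the E-invariant of two band components which are not supported on a common algebra $A/I(\bZ)$.

\section{Homogeneous families and band components}\label{sec:fam}

\subsection{Conventions}\label{ssec:conv}
The field $k$ is algebraically closed. Its characteristic is arbitrary unless we say otherwise. The letters $A$, $B$, $R$ denote basic finite dimensional $k$-algebras. Modules are left modules, and they are finite dimensional unless the context says otherwise. We write $D$ for the $k$-dual, $\hom$ for $\dim\Hom$, and $\per B$ for the category of perfect complexes.

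For each module $X$ the function
\[
\theta_X(N):=\hom(X,N)-\hom(N,\tau X)
\]
depends only on the dimension vector of $N$, and it is linear in this vector \cite{AR85}. Given such a linear form $\theta$, a module $N$ is \emph{$\theta$-semistable} if $\theta(N)=0$ and $\theta\le0$ on its submodules. These modules form an abelian length category, whose simple objects are called \emph{$\theta$-stable} \cite{Ki94}.

Let $X$ be a brick with $\tau X\cong X$. A proper nonzero submodule $N$ satisfies $\hom(X,N)=0<\hom(N,X)$, so $X$ is $\theta_X$-stable. Similarly, each $X'$ with $\Hom(X,X')=0=\Hom(X',X)$ is $\theta_X$-semistable.

\subsection{Homogeneous families}

\begin{Def}
Let $C=C_1\sqcup\dots\sqcup C_q$ be a disjoint union of projective lines, $U\subset C$ a dense affine open subset, and $U_i:=U\cap C_i$. Let $\cX$ be an $A$-$\cO(U)$-bimodule which is free of finite rank $d_i>0$ over each $U_i$. We call $\cX$ a \emph{homogeneous family} if its fibres $X_\lambda:=\cX/\cX\mathfrak m_\lambda$, for $\lambda\in U$, have the following properties.
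\begin{itemize}
\item[(F1)] They are bricks, and $\Hom(X_\lambda,X_\mu)=0$ for $\lambda\neq\mu$.
\item[(F2)] The sequences $0\to X_\lambda\to\cX/\cX\mathfrak m_\lambda^2\to X_\lambda\to0$ are almost split.
\end{itemize}
The family is \emph{faithful} if $\cX$ is a faithful $A$-module.
\end{Def}

\begin{Rem}\label{rem:fam}
(1) Shrinking $U$ does not change the annihilator $I$ of $\cX$. Moreover, $\cX$ is a faithful homogeneous family for $A/I$. Each $U_i$ belongs to a single block of $A/I$, so each block has a faithful homogeneous family.

(2) By semicontinuity we may, and always will, shrink $U$ so that $\theta_i:=\theta_{X_\lambda}$ does not depend on $\lambda\in U_i$. By Section~\ref{ssec:conv}, all fibres are then stable for $\theta:=\theta_1+\dots+\theta_q$.
\end{Rem}

\subsection{Band components}\label{ssec:band}
Let $A$ be tame. Suppose that an irreducible curve in a representation variety of $A$ meets infinitely many orbits of bricks. Then the closure of the union of the orbits which it meets is an irreducible component, in which the orbits of bricks have codimension one. We call it a \emph{band component}. These are precisely the indecomposable, generically $\tau$-regular components without a dense orbit, see \cite[Sec.~3]{GLFS22} or \cite[Prop.~6.1]{Ge23}.

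We write $e_A(Z,Z')$ for the generic value of $\hom(X,\tau X')+\hom(X',\tau X)$ on $Z\times Z'$. A finite set $\bZ=\{Z_1,\dots,Z_q\}$ of band components is \emph{compatible} if $e_A(Z_i,Z_j)=0$ for $i\ne j$. We denote by $I(\bZ)$ the largest ideal which annihilates all modules in $Z_1\cup\dots\cup Z_q$.

We use the following result of Crawley-Boevey \cite[Thm.~5.4]{CB91a}. For each $d$ there are finitely many bimodules $\cX$, each free of finite rank over a localization $k[x,g^{-1}]$, with two properties. The functors $\cX\otimes-$ preserve indecomposability, non-isomorphy and almost split sequences. Their images contain almost all indecomposable $A$-modules of dimension $d$. In particular, almost all bricks of dimension $d$ lie in band components.

\begin{Lem}\label{lem:family}
For each compatible set $\bZ=\{Z_1,\dots,Z_q\}$ there is a homogeneous family such that the orbits of the fibres over $U_i$ are dense in $Z_i$. Its annihilator is $I(\bZ)$.
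\end{Lem}

\begin{proof}
Infinitely many bricks in $Z_i$ are fibres of one of the above bimodules. All its fibres then lie in $Z_i$, their orbits are dense, and (F2) holds. After shrinking $U_i$, all fibres are bricks with the same form $\theta_i$. They are pairwise non-isomorphic and $\theta_i$-stable, hence orthogonal.

Let $i\ne j$. Since $e_A(Z_i,Z_j)=0$, almost every fibre over $U_j$ is orthogonal to some fibre over $U_i$, and so it is $\theta_i$-semistable. We remove the exceptions for all $i,j$. Now a nonzero map $X_\lambda\to X_\mu$ with $\lambda\in U_i$ and $\mu\in U_j$ is injective by $\theta_i$-stability, and surjective by $\theta_j$-stability. Since $Z_i\neq Z_j$, this happens only for finitely many pairs, which we also remove. The last claim follows from density.
\end{proof}

\subsection{Annihilators}

\begin{Prop}\label{prp:finite}
For a tame algebra $A$, only finitely many ideals are of the form $I(\bZ)$ with $\bZ$ compatible.
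\end{Prop}

\begin{proof}
Take the family from Lemma~\ref{lem:family}, and let $N$ be a module. We claim that
\begin{equation}\label{eq:trop}
\hom(X,N)=h_N(\theta):=\max\{\theta(N')\mid N'\subset N\}
\end{equation}
for $X=X_{\lambda_1}\oplus\dots\oplus X_{\lambda_q}$ with general $\lambda_i\in U_i$. Formulas of this kind are well known, see \cite{Fei23}.

Choose a minimal submodule $N'$ at which the maximum is attained. Then $\theta>0$ on the nonzero quotients of $N'$. Hence $\Hom(N',X)=0$ and $\hom(X,N')=\theta(N')$. Moreover, $\theta\le0$ on the submodules of $N/N'$. So a nonzero map $X_\lambda\to N/N'$ embeds $X_\lambda$ into the largest $\theta$-semistable submodule of $N/N'$. This is possible only for finitely many $\lambda$, and \eqref{eq:trop} follows.

For an ideal $I$ we have $\hom(X,D(A/I))=\dim X/IX$. Thus
\[
I\subset I(\bZ)\iff h_{D(A/I)}(\theta)=h_{DA}(\theta).
\]
Therefore $I(\bZ)$ is determined by the preorder which $\theta$ induces on the finite set of dimension vectors of total dimension at most $\dim A$.
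\end{proof}

\section{The order of a faithful family}\label{sec:order}

In this section $B$ is an algebra, not necessarily tame, with a faithful homogeneous family $\cX$. Let $K_i$ be the function field of $C_i$ and $G_i$ the generic fibre of $\cX$ on $C_i$. Since $\cX$ is faithful,
\[
B\subset\Sigma:=\prod_{i=1}^q\End_{K_i}(G_i).
\]

\subsection{Perpendicular modules}
For a $B$-module $X$, let $X^\perp$ be the class of all, possibly infinite dimensional, modules $N$ with $\Hom(X,N)=0=\Ext^1(X,N)$. A module is \emph{$X$-filtered} if it is the union of a chain $0=M_0\subset M_1\subset\cdots$ whose factors lie in $\operatorname{add}X$. By Eklof's lemma,
\begin{equation}\label{eq:eklof}
\Hom(M,N)=0=\Ext^1(M,N)\quad\text{if $M$ is $X$-filtered and } N\in X^\perp.
\end{equation}
For $\lambda\in U_i$ let $L_\lambda\subset G_i$ be the localization of $\cX$ at $\lambda$.

\begin{Lem}\label{lem:perp}
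Let $\lambda\in U$.
\begin{itemize}
\item[(a)] $X_\lambda$ has projective dimension at most one. Hence $\Ext^1(X_\lambda,N)\cong D\Hom(N,X_\lambda)$, naturally in the finite dimensional module $N$.
\item[(b)] All $G_i$, and all $L_\mu$ with $\mu\ne\lambda$, belong to $X_\lambda^\perp$.
\item[(c)] $\dim\Ext^1(X_\lambda,L_\lambda)=1$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) Some finite sum of fibres $X_\mu$ with $\mu\neq\lambda$ is faithful, and so it generates $DB$. By (F1) and (F2) we get $\Hom(DB,\tau X_\lambda)=0$, which is the first claim. The second one is then the Auslander-Reiten formula.

(b) Let $P_1\to P_0$ be a projective resolution of $X_\lambda$. The induced map $\Hom(P_0,L_\mu)\to\Hom(P_1,L_\mu)$ of free $\cO_\mu$-modules of finite rank is bijective modulo $\mathfrak m_\mu$, by (a) and (F1). So it is bijective, and it remains so over the field of fractions.

(c) The $\cO_\lambda$-module $\Ext^1(X_\lambda,L_\lambda)$ is finitely generated. By (a), its reduction modulo $\mathfrak m_\lambda^r$ is dual to $\Hom(\cX/\cX\mathfrak m_\lambda^r,X_\lambda)$. This space has dimension one for $r=1$. The same holds for $r=2$, because the sequence in (F2) does not split. Now apply Nakayama's lemma.
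\end{proof}

\subsection{Lattices}
A \emph{lattice} at a point $p\in C_i$ is a finitely generated $\cO_p$-submodule of $G_i$ which spans $G_i$ and is stable under $B$. Lattices exist because $B$ is finite dimensional. The next lemma is a version of Langton's theorem \cite{La75}.

\begin{Lem}\label{lem:langton}
At each $p\in C\setminus U$ there is a lattice $L_p$ such that $L_p/\mathfrak m_pL_p$ is $\theta$-semistable.
\end{Lem}

\begin{proof}
Let $X$ be the sum of one fibre from each $U_i$, and let $L$ be a lattice at $p$. By Lemma~\ref{lem:perp}~(b), $\Hom(X,L)=0$ and $v(L):=\dim\Ext^1(X,L)$ is finite. For a sublattice $L'\subset L$, the long exact sequence gives $\theta(L/L')=v(L')-v(L)$. Choose $L$ with $v(L)$ minimal. Then $\theta\ge0$ on the quotients of $L/\mathfrak m_pL$. Finally, $\theta(L/\mathfrak m_pL)=0$ since $\mathfrak m_pL\cong L$.
\end{proof}

We now have a lattice $L_p$ at each point of $C$. These are the stalks of a vector bundle $\cV$ on $C$ with a $B$-action. Only finitely many of the stable modules $X_\lambda$ map non-trivially to the finitely many semistable modules from Lemma~\ref{lem:langton}. So we can choose $S\subset U$, with exactly one point on each $C_i$, such that
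\begin{equation}\label{eq:S}
X:=\bigoplus_{\lambda\in S}X_\lambda\quad\text{satisfies}\quad\Hom(X,L_p/\mathfrak m_pL_p)=0\text{ for all }p\in C\setminus S.
\end{equation}
Let $t\in\prod_iK_i$ have simple poles at $S$ and no other poles. We put
\[
\Omega_p:=\{\sigma\in\Sigma\mid\sigma L_p\subset L_p\},\qquad
\Omega:=\bigcap_{p\in S}\Omega_p,\qquad
\Gamma:=\bigcap_{p\notin S}\Omega_p .
\]
Then $\Gamma\cong\prod_i\Mat_{d_i}(k[t])$, and $\Gamma\cap\Omega=\End_{\cO_C}(\cV)$ is finite dimensional.

\subsection{Partial fractions}

\begin{Prop}\label{prp:order}
There is a subalgebra $\Lambda\subset\Sigma$ with the following properties.
\begin{itemize}
\item[(a)] $\Lambda+\Omega=\Sigma$ and $\Lambda\cap\Omega=B$.
\item[(b)] Each $\Lambda$-module, of any dimension, lies in $X^\perp$. Restriction from $\Lambda$-modules to $B$-modules is fully faithful.
\item[(c)] $f\Gamma\subset\Lambda\subset\Gamma$ for some non-constant polynomial $f\in k[t]$.
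\end{itemize}
\end{Prop}

\begin{proof}
(a) We show first that $\Omega/B\in X^\perp$. As a left $B$-module, $\Omega$ is the direct sum of the $L_\lambda^{d_i}$ with $\lambda\in S\cap C_i$. Since $\Hom(X,\Omega)=0$ and $\Ext^2(X,-)=0$, we have to show that
\begin{equation}\label{eq:key}
\Ext^1(X_\lambda,B)\to\Ext^1(X_\lambda,\Omega)
\end{equation}
is bijective for $\lambda\in S\cap C_i$. Both sides have dimension $d_i$, by Lemma~\ref{lem:perp}. Every map $B\to X_\lambda$ factors through the action map $B\to\End_k(X_\lambda)\cong X_\lambda^{d_i}$. By Lemma~\ref{lem:perp}~(a), the action map is therefore injective on $\Ext^1(X_\lambda,-)$. It factors through $\Omega$. So \eqref{eq:key} is injective, hence bijective.

The submodules $t^m\Omega/\Omega$ show that $\Sigma/\Omega$ is $X$-filtered. By \eqref{eq:eklof} the sequence
\[
0\to\Omega/B\to\Sigma/B\to\Sigma/\Omega\to0
\]
splits. Let $\Lambda/B$ be a complement of $\Omega/B$. Then $\Lambda$ is a left $B$-submodule of $\Sigma$ which satisfies both equations in (a). Moreover, $\Lambda/B$ is $X$-filtered and $\Sigma/\Lambda\in X^\perp$.

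Right multiplication by $\sigma\in\Lambda$ sends $B$ into $\Lambda$. So it induces a $B$-linear map $\Lambda/B\to\Sigma/\Lambda$, which vanishes by \eqref{eq:eklof}. Thus $\Lambda$ is a subalgebra.

(b) We have $\Lambda\in X^\perp$, since $\Sigma$ and $\Sigma/\Lambda$ belong to $X^\perp$. In other words, $\Hom_B(x,\Lambda)$ is bijective for a projective resolution $x\colon P_1\to P_0$ of $X$. So $\Hom_B(x,N)=\Hom_B(x,\Lambda)\otimes_\Lambda N$ is bijective for each $\Lambda$-module $N$.

Let $\varphi\colon N\to N'$ be a $B$-linear map between $\Lambda$-modules, and $n\in N$. Then $\sigma\mapsto\varphi(\sigma n)-\sigma\varphi(n)$ defines a $B$-linear map $\Lambda/B\to N'$. It vanishes by \eqref{eq:eklof}, so $\varphi$ is $\Lambda$-linear.

(c) For $p\notin S$ the module $\Sigma/\Omega_p$ is $(L_p/\mathfrak m_pL_p)$-filtered. By \eqref{eq:S} it receives no nonzero map from $X$, and hence none from $\Lambda/B$. Thus $\Lambda\subset\Gamma$. By (a) we get $\Gamma=\Lambda+(\Gamma\cap\Omega)$, so $\Gamma/\Lambda$ is finite dimensional. Its annihilator $\{\sigma\in\Lambda\mid\sigma\Gamma\subset\Lambda\}$ is a right ideal of $\Gamma$ of finite codimension. Such an ideal contains a non-constant polynomial in $t$.
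\end{proof}

\begin{Rem}
The algebra $\Lambda$ plays the role of Schofield's universal localization \cite{Sch85} of $B$ at $X$. For tame hereditary algebras, Crawley-Boevey \cite{CB91b} showed that localizations of this kind are hereditary orders. Our construction is modelled on that case.
\end{Rem}

\section{The nodal curve of a tame algebra}\label{sec:nodal}

We keep the notation of Section~\ref{sec:order}, and assume now that $B$ is tame.

\subsection{Nodal orders}
Let $\Delta\subset C\setminus S$ be the set of zeros of $f$. For $p\in\Delta\cap C_i$ we write $\hO_p$, $\widehat K_p$, $\widehat L_p$ and $\hG_p$ for the completions of $\cO_p$, $K_i$, $L_p$ and $G_i$ at $p$. The $f$-adic completion $\hL$ of $\Lambda$ lies between $f\widehat\Gamma$ and $\widehat\Gamma=\prod_{p\in\Delta}\End_{\hO_p}(\widehat L_p)$. So it is a $k[[f]]$-order in the semisimple algebra $\widehat\Sigma:=\prod_{p\in\Delta}\End_{\widehat K_p}(\hG_p)$.

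We need the following result from \cite{Dr90}. See also \cite[Sec.~1]{BD04} and \cite[Sec.~3.1]{BD18}.

\begin{Thm}[Drozd]\label{thm:drozd}
Let $\hL$ be a $k[[f]]$-order in a semisimple algebra, whose category of finite dimensional modules is not wild. Then $\hL$ is \emph{nodal}. That is, it has a hereditary overorder $H$ with $\rad H=\rad\hL$, such that $H\otimes_{\hL}u$ has length at most two over $\hL$ for each simple $\hL$-module $u$.
\end{Thm}

The finite dimensional $\hL$-modules are the finite dimensional $\Lambda$-modules on which $f$ is nilpotent. By Proposition~\ref{prp:order}~(b), restriction embeds them fully into the $B$-modules. So Theorem~\ref{thm:drozd} applies. We put $J:=\rad H$. The order $H$ is a product of hereditary $\hO_p$-orders $H_p$, for $p\in\Delta$.

We have $H\otimes_{\hL}u\cong\bigoplus_s s^{[s:u]}$, where $s$ runs over the simple $H$-modules. So the length condition says that $\hL/J\subset H/J$ is a product of inclusions of three kinds:
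\[
\Mat_a(k)=\Mat_a(k),\qquad
\Mat_a(k)\xrightarrow{\text{diag}}\Mat_a(k)^2,\qquad
\Mat_a(k)\times\Mat_b(k)\subset\Mat_{a+b}(k).
\]
We call the corresponding simple $H$-modules \emph{plain}, \emph{glued} and \emph{split}, respectively. Let $\oL\subset\oH$ be the product of the inclusions of the last two kinds. Then $\hL$ is the preimage of $\oL$ under $H\to\oH$.

\subsection{Gluing}
Let $\cH$ be the sheaf of $\cO_C$-orders in $\Sigma$ which has completed stalk $H_p$ at $p\in\Delta$, and which agrees with $\mathcal{E}nd(\cV)$ elsewhere. It is hereditary. The \emph{weight} $w_p$ is the number of simple $\cH$-modules at $p$. On each $C_i$, the coherent $\cH$-modules form the category of coherent sheaves on the weighted projective line \cite{GL87} with these weights, see \cite{RV01}.

\begin{Prop}\label{prp:glue}
We have $H^1(C,\cH)=0$. The algebra $B$ is the preimage of $\oL$ under $H^0(C,\cH)\to\oH$, and the sequence
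\begin{equation}\label{eq:glue}
0\to B\to H^0(C,\cH)\oplus\oL\to\oH\to0
\end{equation}
is exact.
\end{Prop}

\begin{proof}
Put $\Gamma':=\cH(C\setminus S)=\Gamma[1/f]\cap H$. This ring maps onto $\oH$, and the preimage of $\oL$ is $\Gamma[1/f]\cap\hL=\Lambda$. Moreover, $H^0(C,\cH)=\Gamma'\cap\Omega$ and $H^1(C,\cH)=\Sigma/(\Gamma'+\Omega)$. Now Proposition~\ref{prp:order}~(a) gives the first two claims. It also gives $\Gamma'=\Lambda+H^0(C,\cH)$, whence the surjectivity in \eqref{eq:glue}.
\end{proof}

\subsection{The weights}
We call a point of $C$ \emph{marked} if it carries a glued or a split simple module.

\begin{Prop}\label{prp:weights}
Let $m_i$ be the number of marked points on $C_i$. Then
\begin{equation}\label{eq:weights}
m_i+\sum_{p\in C_i\text{ unmarked}}\Bigl(1-\frac1{w_p}\Bigr)\le2 .
\end{equation}
\end{Prop}

The proof is given in Appendix~\ref{sec:app}.

\begin{Rem}\label{rem:types}
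(1) If $m_i\geq1$, then $C_i$ is of one of the following two types.
\begin{itemize}
\item[(I)] There are two points, which we call \emph{distinguished}, such that all other points are unmarked and of weight one.
\item[(II)] There is one marked point, which we call \emph{distinguished}. Two further points have weight two, and all others have weight one.
\end{itemize}

(2) The same types appear in the work of Drozd and Voloshyn \cite{DV12} on vector bundles over noncommutative nodal curves. We need to derive them from the tameness of $B$, and do so directly.
\end{Rem}

\subsection{Example}
Let $B$ be given by an arrow $a\colon1\to2$ and loops $\alpha$ at $1$ and $\beta$ at $2$, with $\alpha^2=0=\beta^2$. The representations
\[
a=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
\alpha=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}0&0\\\lambda&0\end{pmatrix}\qquad(\lambda\in k^*)
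\]
form a faithful homogeneous family. The only marked point is $\lambda=0$. There $\hL$ is Morita equivalent to $k\langle\!\langle\alpha,\beta\rangle\!\rangle/(\alpha^2,\beta^2)$. This point has weight two, and its two simple modules are glued to each other.

\section{Tame algebras with a faithful family}\label{sec:class}

\subsection{Algebras of skewed-gentle type}
A skewed-gentle algebra \cite{GP99} arises from a gentle presentation by replacing the relation $\varepsilon^2$ with $\varepsilon^2-\varepsilon$ for certain \emph{special} loops $\varepsilon$. Skewed-gentle algebras are derived tame \cite{GP99}, \cite{BMM03}: for given dimensions of the cohomology groups, the indecomposable complexes lie in finitely many one-parameter families.

\begin{Def}
An algebra $B$ is of \emph{skewed-gentle type} if $B\cong\End_{D^b(R)}(T)^{\op}$, where $R$ is a skewed-gentle algebra of finite global dimension and $\Hom(T,T[j])=0$ for all $j\ne0$.
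\end{Def}

In this case $T$ lifts to a bounded complex of finite dimensional bimodules \cite{Ke00}, and
\[
\Phi:=T\otimes_B^{\mathbf L}-\colon\per B\to D^b(R)
\]
is fully faithful. For tame concealed and tubular algebras we refer to \cite{Ri84}.

\begin{Thm}\label{thm:class}
Let $B$ be a connected algebra with a faithful homogeneous family. Then $B$ is tame if and only if it is tame concealed, tubular, or of skewed-gentle type.
\end{Thm}

We prove this in Section~\ref{ssec:pfclass}, after constructing the algebra $R$.

\subsection{The algebra $R$}\label{ssec:R}
Let $B$ be tame, and suppose that each $C_i$ contains a marked point. The following is a variant of the gluing construction of Burban and Drozd \cite{BD18}. Paths are composed from right to left.

If $C_i$ is of type (I), let $w,w'$ be the weights of its distinguished points. We let $R_i$ be the path algebra of the quiver which consists of two paths, of lengths $w$ and $w'$, from a common source to a common sink.

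If $C_i$ is of type (II), let $w$ be the weight of its distinguished point. We let $R_i$ be given by the path $0\to1\to\dots\to w$, with special loops at $0$ and $w$. Splitting the two idempotents shows that $R_i$ is hereditary of type $\widetilde{\mathsf D}_{w+2}$, where $\widetilde{\mathsf D}_3$ means the alternating $\widetilde{\mathsf A}_3$.

So $R_i$ is tame hereditary of tubular type $(w,w')$, respectively $(2,2,w)$. Put $R_0:=\prod_iR_i$. For each ordinary arrow $a$, with target $\operatorname{t}(a)$, put
\[
F_a:=D(e_{\operatorname{t}(a)}R_0/aR_0).
\]
If $a$ is not the last arrow of its path, then $F_a$ is simple. For the last arrow, $F_a$ is the uniserial module along the other path in type (I), and a thin sincere module with all arrows nonzero in type (II). As $a$ runs through one of the paths, the $F_a$ thus form the mouth of a tube, whose rank is the length of that path \cite{Ri84}.

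A tame hereditary algebra is derived equivalent to a weighted projective line, in such a way that regular modules correspond to torsion sheaves \cite{GL87}. Each $C_i$ has at most three points which are weighted or distinguished, and $\operatorname{PGL}_2(k)$ acts $3$-transitively on $\mathbb P^1$. So there is an equivalence
\[
\Psi\colon D^b(\coh\cH)\to D^b(R_0)
\]
and a bijection $s\mapsto a_s$, from the simple $\cH$-modules at distinguished points to the ordinary arrows, such that $\Psi(s)\cong F_{a_s}$.

We obtain $R$ from $R_0$ as follows.
\begin{itemize}
\item For each pair $\{s,s'\}$ of simple modules which are glued to each other, add one vertex $\omega_s=\omega_{s'}$.
\item For each split simple module $s$, add a vertex $\omega_s$ with a special loop.
\item For each glued or split $s$, add an arrow $b_s\colon\operatorname{t}(a_s)\to\omega_s$ and the relation $b_sa_s=0$.
\end{itemize}
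Inspection of the vertices $\operatorname{t}(a_s)$ and $\omega_s$ shows that $R$ is skewed-gentle. Its Gabriel quiver has no oriented cycles, so its global dimension is finite.

\subsection{Proof of Theorem~\ref{thm:class}}\label{ssec:pfclass}
(1) Suppose that $B$ is tame and that some $C_i$ has no marked point. By Proposition~\ref{prp:glue}, the corresponding central idempotent of $\Sigma$ lies in $B$. So $C=C_i$ and
\[
B=H^0(C,\cH)=\End_\cH(\cH)^{\op},\qquad \Ext^1_\cH(\cH,\cH)=0 .
\]
To see that $\cH$ is a tilting bundle, let $\mathcal F$ be a coherent $\cH$-module with $\Ext^*_\cH(\cH,\mathcal F)=0$. Let $S=\{\lambda\}$, and let $x$ be a projective resolution of $X_\lambda$. By Lemma~\ref{lem:perp}~(b), the map $\cH\otimes_Bx$ is generically bijective. So it is injective, with a torsion cokernel $\mathcal T$, and $\Ext^*_\cH(\mathcal T,\mathcal F)=0$. The sheaf $\mathcal T$ maps onto the simple $\cH$-module $X_\lambda$, and $\lambda$ has weight one. Hence $\mathcal F$ has rank zero. Since it has no sections, it vanishes.

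By \eqref{eq:weights} the weighted projective line is domestic or tubular. So $B$ is tame concealed or tubular, by \cite{LM96}.

(2) Suppose that $B$ is tame and that each $C_i$ has a marked point. Let $R$ be as in Section~\ref{ssec:R}. No ordinary arrow starts at a new vertex. So injective $R_0$-modules are injective over $R$, and $D^b(R_0)$ is a full subcategory of $D^b(R)$.

The simple $R$-modules at the new vertices are projective. They correspond bijectively to the simple $\oL$-modules $u$, and we use this to view $\oL$-modules as $R$-modules. By construction, the quotient of the injective hull of $u$ by $u$ is $F_{a_s}\oplus F_{a_{s'}}$ in the glued case, and $F_{a_s}$ in the split case. In both cases it is $\Psi(\oH\otimes_{\oL}u)$. So the $R$-module $V$ which corresponds to $\oL$ has an injective hull $I$ with
\[
0\to V\to I\to\Psi(\oH)\to0,
\]
and this sequence is compatible with the right actions of $\oL$.

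Put $N:=\Psi(\cH)$. Let $\delta\colon N\to\Psi(\oH)\to V[1]$ be induced by $\cH\to\oH$, and complete it to a triangle
\[
V\to T\to N\xrightarrow{\delta}V[1].
\]
Since $N$ vanishes at the new vertices, $\Hom(V,N[j])=0=\Hom(N,I[j])$ for all $j$. The first equation yields a long exact sequence
\[
\cdots\to\Hom(T,T[j])\to\Hom(N,N[j])\oplus\Hom(V,V[j])\to\Hom(N,V[j+1])\to\cdots .
\]
The second one gives $\Hom(N,V[j+1])\cong\Ext^j_\cH(\cH,\oH)$. This is $\oH$ for $j=0$, and zero otherwise. By Proposition~\ref{prp:glue}, the middle term also vanishes for $j\ne0$.

For $j=0$ the last map is $(\alpha,\beta)\mapsto\delta\alpha-\beta[1]\delta$, which is the surjection in \eqref{eq:glue}. We conclude that $\Hom(T,T[j])=0$ for $j\ne0$. The ring homomorphism $\End(T)\to\End(N)\times\End(V)$ identifies $\End(T)^{\op}$ with $B$. So $B$ is of skewed-gentle type.

(3) Conversely, tame concealed and tubular algebras are tame \cite{Ri84}. Let $B$ be of skewed-gentle type. If $B$ were wild, minimal projective presentations would give a two-parameter algebraic family of pairwise non-isomorphic indecomposable objects in $\per B$. Its image under $\Phi$ is such a family in $D^b(R)$. It cannot be covered by finitely many one-parameter families, which contradicts the derived tameness of $R$. \qed

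\begin{Rem}
(1) By the dichotomy of \cite{BeD03}, the argument in (3) shows that algebras of skewed-gentle type are derived tame. So all tame algebras with a faithful homogeneous family are derived tame.

(2) If all $C_i$ are of type (I) and no simple module is split, then $R$ is gentle. In this case $B$ itself is gentle, by the theorem of Schr\"oer and Zimmermann \cite{SZ03}.
\end{Rem}

\subsection{Stable tubes}
An Auslander-Reiten component is \emph{generalized standard} if the infinite radical vanishes between any two of its modules.

\begin{Cor}
A tame algebra $B$ with a faithful generalized standard stable tube is tame concealed, tubular, or of skewed-gentle type.
\end{Cor}

\begin{proof}
The tube generates $DB$ and contains no injective module. Being generalized standard, it therefore receives no nonzero map from $DB$. So its modules have projective dimension at most one. Its mouth consists of pairwise orthogonal bricks \cite{Sk01}. Hence its additive closure is a uniserial abelian subcategory which is closed under extensions \cite[3.1]{Ri84}.

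Let $r$ be the rank of the tube and $M$ a module of quasi-length $r$ in it. Then $M$ is a brick with $\Ext^1(M,M)=k$ and $\Ext^2(M,M)=0$. So the representation scheme is smooth at $M$, and the orbit of $M$ has codimension one in the component $Z$ through $M$. Thus $Z$ is a band component.

Take a smooth curve in $Z$ which is transversal to this orbit at $M$. Its infinitesimal neighbourhoods of $M$ give modules in the tube of quasi-lengths $r,2r,3r,\dots$, and $I(\{Z\})$ annihilates them. Every module in the tube is a subquotient of one of these. So $I(\{Z\})=0$, and Theorem~\ref{thm:class} applies.
\end{proof}

\section{Band components and simple closed curves}\label{sec:curves}

\subsection{Closed curves for gentle algebras}\label{ssec:ops}
We write $i(\gamma,\gamma')$ for the geometric intersection number of two free homotopy classes of closed curves, and extend it additively to sums of curves. For a primitive curve, $i(\gamma,\gamma)=0$ means that $\gamma$ is simple. For complexes we put $\hom^*(Y,Y'):=\sum_j\hom(Y,Y'[j])$.

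To a gentle algebra, Opper, Plamondon and Schroll \cite[Secs.~2 and~3]{OPS} attach a compact oriented surface with the following properties.
\begin{itemize}
\item The indecomposable perfect complexes are the string complexes and the band complexes $P(\gamma,\mu,m)$. Here $\gamma$ is a graded primitive closed curve, or equivalently a graded homotopy band, and the monodromy is a Jordan block of size $m$ with eigenvalue $\mu\in k^*$. Reversing $\gamma$ inverts $\mu$. Only finitely many strings and bands give complexes of bounded size in a bounded range of degrees.
\item If $P=P(\gamma,\mu,1)$ is not a shift of $P'=P(\gamma',\mu',1)$, then
\begin{equation}\label{eq:ops}
\hom^*(P,P')=i(\gamma,\gamma').
\end{equation}
\end{itemize}

Let $\kar(k)\ne2$. By \cite{GP99}, a skewed-gentle algebra $R$ is Morita equivalent to the skew group algebra of a gentle algebra $\widetilde R$ by an involution $\sigma$ which acts freely on the arrows. We write $\res$ and $\ind$ for restriction and induction, and $\chi$ for the twist by the sign character. The standard arguments of \cite{RR85} give
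\begin{equation}\label{eq:res}
\hom^*(\res Y,\res Y')=\hom^*(Y,Y')+\hom^*(Y,\chi Y'),
\end{equation}
as well as the following alternative for an indecomposable $Y\in D^b(R)$. See also \cite{Am21}.
\begin{itemize}
\item[($\alpha$)] $\chi Y\cong Y\cong\ind P$ and $\res Y\cong P\oplus\sigma P$ for an indecomposable $P$.
\item[($\beta$)] $\res Y$ is indecomposable, and $Y\not\cong\chi Y$ are the only objects with this restriction.
\end{itemize}

\subsection{Topological description}
For a factor algebra $B$ of $A$, let $\Band_A(B)$ be the set of band components of $A$ which consist of $B$-modules.

\begin{Thm}\label{thm:curves}
Let $A$ be a tame algebra over an algebraically closed field $k$. There are finitely many factor algebras $A_1,\dots,A_n$ of $A$ with the following properties.
\begin{itemize}
\item[(a)] Each compatible set of band components of $A$ is contained in some $\Band_A(A_j)$. In particular, in each dimension almost all bricks are modules over some $A_j$.
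\item[(b)] Each block $B$ of each $A_j$ is tame concealed, tubular, or of skewed-gentle type.
\item[(c)] Let $\kar(k)\neq2$. For each such block $B$ there are a compact oriented surface, a constant $\kappa\in\{\frac12,2,3,4,6\}$, and an injective map $Z\mapsto\gamma(Z)$ from $\Band_A(B)$ to the isotopy classes of systems of one or two disjoint simple closed curves, such that
\[
e_A(Z,Z')=\kappa\cdot i(\gamma(Z),\gamma(Z'))\quad\text{for all }Z,Z'\in\Band_A(B).
\]
\end{itemize}
\end{Thm}

\begin{proof}
Let $A_1,\dots,A_n$ be the algebras $A/I(\bZ)$ with $\bZ$ compatible. They are finite in number by Proposition~\ref{prp:finite}, and (a) is clear from Section~\ref{ssec:band}. Part (b) follows from Lemma~\ref{lem:family}, Remark~\ref{rem:fam} and Theorem~\ref{thm:class}. We prove (c) in three steps.

\medskip
(i) If $B$ is tame concealed or tubular, put $R:=B$ and let $\Phi$ be the identity. In all cases $R$ is derived tame and of finite global dimension. Let $Z\in\Band_A(B)$, with fibres $X_\lambda$ as in Lemma~\ref{lem:family}. Let $P_\lambda$ be a minimal projective presentation of $X_\lambda$ over $B$, and put $Y_\lambda:=\Phi P_\lambda$.

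The $Y_\lambda$ are indecomposable, pairwise non-isomorphic and of bounded size. Over a derived tame algebra, almost all indecomposable complexes with given cohomology dimensions are fixed by the Auslander-Reiten translation \cite{Ba07}. So, for almost all $\lambda$, Serre duality gives
\[
\Hom(P_\lambda,P)\cong D\Hom(P,P_\lambda[1])\quad\text{for all }P\in\per B.
\]
Taking $P=B[2]$ we get $H^{-1}(P_\lambda)=0$, that is, $P_\lambda\cong X_\lambda$. Thus $\End(Y_\lambda)=k$, and for general fibres of $Z$ and $Z'$ we obtain
\begin{equation}\label{eq:e}
e_A(Z,Z')=\hom(X_\lambda,X'_\mu)+\hom(X'_\mu,X_\lambda)=\hom^*(Y_\lambda,Y'_\mu).
\end{equation}

For injectivity we will use the following observation. Suppose that infinitely many $Y_\lambda$ and infinitely many $Y'_\mu[j]$, for a fixed $j$, belong to the same algebraic family over an irreducible curve. By constructibility, each of the two families accounts for almost all points of this curve. So $X_\lambda\cong X'_\mu[j]$ for infinitely many pairs, whence $j=0$ and $Z=Z'$.

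\medskip
(ii) If $B$ is tame concealed, its homogeneous bricks form a single family. We take the core curve of an annulus.

Let $B$ be tubular, and let $\kappa\in\{2,3,4,6\}$ be the least common multiple of the weights. We use the description of $D^b(B)$ in \cite{LM93}. The radical of the Grothendieck group is $\mathbb Z^2$, and the Euler form on it is $\kappa$ times the determinant. Up to shift, the $\tau$-invariant bricks form one algebraic one-parameter family for each slope. Their classes are the primitive vectors of $\mathbb Z^2$. Between two such bricks of different slopes, morphisms exist in only one degree.

Identify $\mathbb Z^2$ with the first homology of the torus, and let $\gamma(Z)$ be the simple closed curve of class $\pm[X_\lambda]$. The claim follows from (i), since intersection numbers on the torus are absolute values of determinants.

\medskip
(iii) Let $B$ be of skewed-gentle type. We take the surface of $\widetilde R$, which may be disconnected, and $\kappa=\frac12$. For infinitely many $\lambda$, the object $Y_\lambda$ falls under the same case ($\alpha$) or ($\beta$), and $\res Y_\lambda$ has a summand $P(\gamma,\mu_\lambda,m)$ with the same $\gamma$ and $m$. We fix such a set of parameters $\lambda$.

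In case ($\alpha$), the endomorphism ring of this summand embeds into $\End(Y_\lambda)=k$. So $m=1$, and $Y_\lambda$ belongs to the family $\ind P(\gamma,\mu,1)$, $\mu\in k^*$. We put $\gamma(Z):=\gamma+\sigma\gamma$.

In case ($\beta$), the complex $P(\gamma,\mu,m)$ is $\sigma$-invariant for infinitely many $\mu$. So $\sigma$ does not reverse the homotopy band $\gamma$, but rotates it. Since $\sigma$ acts freely on the letters and $\gamma$ is primitive, this band has the form $v\cdot\sigma(v)$. Place a Jordan block of size $m$ with eigenvalue $\nu\in k^*$ on the first letter of $v$ and on the first letter of $\sigma(v)$. This defines an equivariant complex $Y(\nu)$ with $\chi Y(\nu)\cong Y(-\nu)$. The restrictions of the $Y(\nu)$ run through all $P(\gamma,\mu,m)$. So each $Y_\lambda$ is some $Y(\nu)$, and $\End(Y_\lambda)=k$ forces $m=1$. We put $\gamma(Z):=\gamma$.

Now fix a general $Y=Y_\lambda$ for $Z$, and then a general $Y'=Y'_\mu$ for $Z'$. We claim that the two summands in \eqref{eq:res} are equal. This is clear if $\chi Y'\cong Y'$. Otherwise it holds because $\nu\mapsto\hom^*(Y,Y'(\nu))$ is constant outside a finite set. By \eqref{eq:e}, \eqref{eq:res} and \eqref{eq:ops},
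\[
2\,e_A(Z,Z')=\hom^*(\res Y,\res Y')=i(\gamma(Z),\gamma(Z')).
\]
We have $e_A(Z,Z)=0$ by (F1). So the curves in $\gamma(Z)$ are simple, and they can be chosen disjoint. Finally, $\gamma(Z)$ determines the family $\ind P(\gamma,\mu,1)$, respectively $Y(\nu)$, up to shift. So $Z\mapsto\gamma(Z)$ is injective by (i).
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prp:weights}}\label{sec:app}

Fix a component $C_i$. Put $\Delta_i:=\Delta\cap C_i$, and let $\lambda$ be the point of $S$ on $C_i$. We construct families of $B$-modules whose dimension is bounded linearly in an integer $r$. If \eqref{eq:weights} fails, their number of parameters grows quadratically in $r$.

\medskip
(1) \emph{Local modules.} A \emph{rank one module} at $p\in\Delta_i$ is a finitely generated $\hL$-module $N$ with a homomorphism $\rho\colon N\to\hG_p$ which induces $N[1/f]\cong\hG_p$. Since $\hL[1/f]=\widehat\Sigma$, a homomorphism between two rank one modules at $p$ induces a scalar in $\widehat K_p$.

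Fix $l\ge1$. For each $p\in\Delta_i$ we choose a finite poset $\Pi_p$ and rank one modules $(N_a,\rho_a)$, for $a\in\Pi_p$, with the following property.
\begin{itemize}
\item[($*$)] All homomorphisms $N_a\to N_b$ induce scalars in $\hO_p$. One of them induces a unit if and only if $a\le b$.
\end{itemize}
Below, $P_s$ is the projective cover of a simple $H$-module $s$. If $s$ lies at $p$, we view $P_s$ as a lattice in $\hG_p$.

If $p$ is unmarked, take $w_p$ consecutive members of the chain of $H_p$-lattices in $\hG_p$. Multiplication by $\mathfrak m_p$ shifts this chain by $w_p$ steps. So ($*$) holds for a chain $\Pi_p$ with $w_p$ elements.

If $p$ carries a split module $s=u^+\oplus u^-$, take the preimages $N_\pm\subset P_s$ of $u^\pm$. Since $HN_\pm=P_s$, all scalars lie in $\hO_p$. A unit acts on $s$ by an element of $k^*$, so it does not map $N_\pm$ into $N_\mp$. Thus ($*$) holds for an antichain $\Pi_p$ with two elements.

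Otherwise $p$ carries a module $s$ which is glued to some $s'$. Both restrict to the same simple $\hL$-module $u$. Take the fibre products
\[
N_j:=P_s\times_u(P_{s'}/J^jP_{s'})\qquad(1\le j\le l),
\]
where $\rho_j$ is the projection onto $P_s$. Again all scalars lie in $\hO_p$, and for $j\ge j'$ the projection $N_j\to N_{j'}$ induces $1$. Since $s\not\cong s'$ over $H$, we have $HN_j=P_s\oplus P_{s'}/J^jP_{s'}$, and so $N_j/JN_j=u$. Therefore a homomorphism $N_j\to N_{j'}$ which induces a unit is surjective. It then maps $\ker\rho_j=JP_{s'}/J^jP_{s'}$ onto $\ker\rho_{j'}$, which forces $j\ge j'$. Thus ($*$) holds for a chain $\Pi_p$ with $l$ elements.

\medskip
(2) \emph{Global modules.} Let $W$ be a vector space whose dimension $r$ is divisible by all $|\Pi_p|$. For each $p\in\Delta_i$ fix a decomposition $W=\bigoplus_{a\in\Pi_p}W_a$ into subspaces of equal dimension. Put
\[
N_p:=\bigoplus_{a\in\Pi_p}N_a\otimes W_a,\qquad N:=\bigoplus_{p\in\Delta_i}N_p,\qquad \mathbb G:=\prod_{p\in\Delta_i}\GL(W).
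\]
For $h=(h_p)\in\mathbb G$, let $\rho^h_p\colon N_p\to\hG_p\otimes W$ be given by $\rho_a\otimes h_p$ on the summand with index $a$. Put $V:=\cV(C_i\setminus\{\lambda\})\otimes W$. We define a $\Lambda$-module $M(h)$ by the sequence
\begin{equation}\label{eq:M}
0\to M(h)\to V[1/f]\oplus N\to\bigoplus_{p\in\Delta_i}\hG_p\otimes W\to0,
\end{equation}
where the last map is $(v,n)\mapsto(v-\rho^h_p(n_p))_p$.

There is an integer $c$, independent of $r$ and $h$, such that the image of each $\rho_a$ lies between $f^c\widehat L_p$ and $f^{-c}\widehat L_p$. Since $V[1/f]$ is dense in the last term of \eqref{eq:M}, the last map is indeed surjective. The projection of $M(h)$ to $V[1/f]$ lies between $f^cV$ and $f^{-c}V$. Moreover, $f$ acts bijectively on $V[1/f]$ and on the last term of \eqref{eq:M}. So the two projections identify $M(h)[1/f]$ with $V[1/f]$, and the $f$-adic completion of $M(h)$ with $N$.

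Put $L:=t^mL_\lambda\otimes W$. By Serre's theorems we can choose $m$, independently of $r$ and $h$, such that
\begin{equation}\label{eq:serre}
f^cV+L=G_i\otimes W,\qquad\text{and}\qquad f^cV\cap L\text{ generates }L\text{ over }\cO_\lambda .
\end{equation}
Consider the $B$-module
\[
M_0(h):=\{(v,n)\in M(h)\mid v\in L\}.
\]
The space $V_0:=f^{-c}V\cap L$ is finite dimensional and stable under $\GL(W)$. So $N_0:=\{n\in N\mid\rho_p^h(n_p)\in V_0\text{ for all }p\}$ is a finite dimensional $B$-module which does not depend on $h$. Now $M_0(h)$ is the kernel of a $B$-linear map on $V_0\oplus N_0$ which depends algebraically on $h$. Hence the $M_0(h)$ form an algebraic family over a dense open subset of $\mathbb G$. Their dimension is at most $\dim V_0+\sum_p\dim\ker\rho^h_p=c'r$, where $c'$ does not depend on $r$.

\medskip
(3) \emph{Isomorphisms.} Suppose that $M_0(h)\cong M_0(h')$. By \eqref{eq:serre}, the quotient $M(h)/M_0(h)\cong(G_i\otimes W)/L$ is $X$-filtered. By \eqref{eq:eklof} and Proposition~\ref{prp:order}~(b), the isomorphism and its inverse extend uniquely. This gives an isomorphism of $\Lambda$-modules $\varphi\colon M(h)\to M(h')$.

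After inverting $f$, it becomes an automorphism of $V[1/f]$ over $\Lambda[1/f]=\Gamma[1/f]$. So it is given by some $g\in\GL(K_i\otimes W)$, which is regular and invertible outside $\Delta_i\cup\{\lambda\}$. By the second part of \eqref{eq:serre} we have $gL=L$. So $g$ is regular and invertible at $\lambda$, too.

Let $p\in\Delta_i$ and $a\in\Pi_p$. Composition with $\rho^h_p$ gives a map
\[
\Hom_{\hL}(N_a,N)\to\Hom_{\widehat\Sigma}(\hG_p,\hG_p\otimes W)=\widehat K_p\otimes W.
\]
Let $\Xi_a^h$ be the $\hO_p$-span of its image. By ($*$) we have $\sum_a\Xi^h_a=\hO_p\otimes W$, and the image of $\Xi^h_a$ in $W$ is $h_p(W_{\ge a})$, where $W_{\ge a}:=\bigoplus_{b\ge a}W_b$. The completion $\widehat\varphi$ is a $\hL$-linear automorphism of $N$ with $\rho^{h'}\widehat\varphi=g\rho^h$. Thus $g\,\Xi^h_a=\Xi^{h'}_a$ for all $a$.

It follows that $g$ is regular and invertible at all points of $C_i$, so it is constant. Moreover $h'_p\in g\,h_p\mathbb G_p$ for all $p$, where $\mathbb G_p\subset\GL(W)$ is the common stabilizer of the $W_{\ge a}$ with $a\in\Pi_p$.

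\medskip
(4) \emph{Counting parameters.} The dimension of $\GL(W)/\mathbb G_p$ is $\frac12\delta_pr^2$. Here $\delta_p=1-1/|\Pi_p|$ for a chain, and $\delta_p=1$ for the antichain. By (3), each isomorphism class in our family has codimension at least
\[
\epsilon r^2,\qquad\text{where}\quad\epsilon:=\tfrac12\sum_{p\in\Delta_i}\delta_p-1 .
\]
If \eqref{eq:weights} fails, we can choose $l$ so large that $\epsilon>0$.

On the other hand, $B$ is tame. So its modules of dimension $d$ are covered by finitely many algebraic families with at most $d$ parameters. In any irreducible family of such modules, some isomorphism class therefore has codimension at most $d$. We get $\epsilon r^2\le c'r$ for arbitrarily large $r$, a contradiction. \qed

\end{document}
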